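\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Rc}{\mathcal{R}}
\DeclareMathOperator{\grad}{grad}

\begin{document}
\title{Polar foliations on positively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Polar foliations of codimension $q\geq 2$ on compact simply connected manifolds of positive sectional curvature are classified up to foliated diffeomorphism, apart from one case with $q=2$ and Weyl group $C_3$. They are the polar foliations of the compact rank one symmetric spaces. This extends the theorem of Fang, Grove, and Thorbergsson from group actions to foliations, where many inhomogeneous examples occur.

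The main tool is a connection assembled from the slices of the foliation, which is automatically flat if $q\geq 3$. It also determines, with no assumption on the curvature, all polar foliations of codimension at least three whose leaf space is diffeomorphic to a spherical Weyl chamber.
\end{abstract}

\maketitle

\section{Introduction}

A singular Riemannian foliation is \emph{polar} if every regular point lies in a \emph{section}, that is, a complete totally geodesic submanifold that meets all leaves orthogonally and whose dimension is the codimension of the foliation. On round spheres these are the isoparametric foliations \cite{Te85}. Thorbergsson \cite{Th91} proved that the irreducible ones of codimension at least two are homogeneous. The classification in codimension one was completed in \cite{Mi13} and \cite{Ch20}.

Dom\'inguez-V\'azquez \cite{DV16} discovered that homogeneity fails on complex projective spaces. He classified the irreducible polar foliations of $\C P^n$, up to one case, and found inhomogeneous examples in every codimension. The classification was continued in \cite{DVG18} and \cite{DVK25}, and was recently completed for all compact rank one symmetric spaces by Dom\'inguez-V\'azquez, Mendes, and Radeschi \cite{DMR26}. For symmetric spaces of higher rank, see Lytchak \cite{Ly14} and Wiesendorf \cite{Wi26}.

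All these results concern a symmetric metric. For group actions it is known that the sign of the curvature is enough. Fang, Grove, and Thorbergsson \cite{FGT17} proved that a polar action of cohomogeneity at least two on a compact simply connected manifold of positive curvature is equivariantly diffeomorphic to a polar action on a rank one symmetric space. In view of \cite{DV16}, it is natural to ask what happens when there is no group. Do further inhomogeneous polar foliations, or further manifolds, appear in positive curvature? The purpose of this paper is to show that they do not, with one possible exception.

We first fix some terminology. Let $\F$ be a polar foliation of codimension $q$ on a compact simply connected manifold $M$. The leaf space is a quotient $\Sigma/W$, where $\Sigma$ is the universal cover of a section and the \emph{Weyl group} $W$ is generated by reflections. We say that $\F$ is of \emph{spherical type} if $\Sigma$ is equivariantly diffeomorphic to the sphere $S^q$ with a linear action of $W$. This is not a condition on the metric of $\Sigma$, and it holds for all nontrivial polar foliations with $q\geq2$ in positive curvature. Each mirror $\alpha$ of $W$ has a \emph{multiplicity} $m_\alpha$, which is the drop in the dimension of the leaves at a generic point of the mirror. If $L$ is a regular leaf, we call
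\[
d(\F)=\sum_\alpha m_\alpha-\dim L
\]
the \emph{defect} of $\F$.

\begin{maintheorem}\label{main1}
Let $M$ be a compact simply connected manifold of positive sectional curvature, and let $\F$ be a polar foliation of codimension $q\geq 2$ on $M$ whose regular leaves have positive dimension. If $q=2$ and the Weyl group is of type $C_3$, assume that $d(\F)\leq 3$.

Then $(M,\F)$ is foliated diffeomorphic to a polar foliation on a compact rank one symmetric space. This space is:
\begin{itemize}
\item a sphere, if $d(\F)=0$,
\item a complex projective space, if $d(\F)=1$,
\item a quaternionic projective space, if $d(\F)=3$,
\item the Cayley plane, if $d(\F)=7$, and then $q=2$.
\end{itemize}
No other value of $d(\F)$ occurs.
\end{maintheorem}

In particular, there is no exception if $q\geq 3$. The statement is false for $q=1$, since some positively curved Eschenburg and Bazaikin spaces have cohomogeneity one. We do not settle the case $q=2$, $W=C_3$, $d(\F)\geq 4$. It contains the actions of $\mathrm{SU}(3)\cdot\mathrm{SU}(3)$ and $\mathrm{SO}(3)\times \mathrm{G}_2$ on the Cayley plane, both of defect $7$. Already for actions, the type $C_3$ needs a separate classification; see \cite{KL14}, \cite{FGT16}, and \cite{GK16}.

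For $q\geq 3$, Main Theorem~\ref{main1} is a consequence of a structure theorem in which curvature plays no role. We do not know of an earlier version of it, even for actions.

\begin{maintheorem}\label{main2}
Let $\F$ be a polar foliation of spherical type and codimension $q\geq 3$ on a compact simply connected manifold $M$. Then there are an isoparametric foliation $\F_0$ of codimension $q$ on a round sphere $S^N$, a compact connected group $H$ of isometries of $S^N$ that preserve each leaf of $\F_0$, and a compact connected $H$-manifold $P$, such that:
\begin{itemize}
\item $H$ acts freely on $P\times S^N$, and
\item $(M,\F)$ is foliated diffeomorphic to $(P\times S^N)/H$, with the foliation induced by $P\times\F_0$.
\end{itemize}
\end{maintheorem}

By Main Theorem~\ref{main1}, the results of \cite{DV16} become theorems about arbitrary metrics of positive curvature. For example, the role of prime numbers found there persists:

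\begin{theorem*}
Let $M$ be a compact simply connected manifold of positive sectional curvature and dimension $2n$, with $b_2(M)\neq 0$. If $M$ carries a polar foliation $\F$ of codimension at least three with irreducible Weyl group, then $M$ is diffeomorphic to $\C P^n$. If moreover $n+1$ is prime, then $\F$ is the orbit foliation of a smooth action of a compact Lie group.
\end{theorem*}

Let us describe the method. The arguments of \cite{FGT17} and \cite{Ly14} cover a chamber system by a Tits building and then use the classification of compact buildings. We use no buildings. Each mirror $\alpha$ determines a Euclidean subbundle $E_\alpha$ of $TL$. These subbundles need not be independent, so we form their abstract direct sum and add a trivial bundle of rank $q+1$. The slices of $\F$, which are isoparametric, define a connection on the resulting bundle. Each component of its curvature involves only three mirrors. If $q\geq 3$, three mirrors always meet, and the component vanishes because it can be computed inside a slice. Parallel frames then develop $L$ onto an isoparametric submanifold of a sphere. For $q=2$ the curvature need not vanish, and this is how the Cayley plane arises.

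The reduction to three mirrors is a differential version of the local characterization of buildings by Tits \cite{Ti81}. Connections built from slices appear in the proofs of Thorbergsson's theorem by Olmos \cite{Ol93} and by Heintze and Liu \cite{HL99}, where the ambient Euclidean space is given in advance. As in \cite{FGT17}, positive curvature enters through the structure of the sections and through the work of Wilking \cite{Wi07}.

The paper is organized as follows. In Section~\ref{sec:connection} we construct the bundles $E_\alpha$ and the connection. In Section~\ref{sec:comparison} we show that these bundles determine the foliation smoothly. Section~\ref{sec:developing} contains the proof of Main Theorem~\ref{main2}. Main Theorem~\ref{main1} is proved in Section~\ref{sec:positive} for $q\geq 3$, and in Section~\ref{sec:two} for $q=2$.

\section{The connection of a polar foliation}\label{sec:connection}

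In this section we recall the basic structure of polar foliations (\S\ref{subsec:param}), and we derive from it the root distributions (\S\ref{subsec:roots}) and the connection (\S\ref{subsec:conn}). We use the theory of isoparametric submanifolds of Euclidean spaces as developed in \cite{Te85}. The derivative of a vector-valued function in a direction $X$ is written $\partial_X$.

\subsection{Parametrizations}\label{subsec:param}

The following statement combines Alexandrino's theorems on slices and equifocality \cite{Al04} with the absence of exceptional leaves on simply connected manifolds; see \cite{AT06}, \cite{Ly10}, and \cite{Al11}.

\begin{theorem}\label{th:known}
Let $\F$ be a polar foliation of codimension $q$ on a compact simply connected manifold $M$, and let $L$ be a regular leaf. Then the leaves are compact. Moreover, there are a complete simply connected manifold $(\Sigma,g)$ of dimension $q$, a discrete group $W$ generated by reflections of $\Sigma$, with closed chamber $C$, and a smooth map $\Psi\colon L\times\Sigma\to M$ with the following properties.
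\begin{itemize}
\item[(a)] Each $\Psi(c,\cdot)$ is a totally geodesic isometric immersion onto a section.
\item[(b)] Each $\Psi_z=\Psi(\cdot,z)$ is a submersion onto a leaf $L_z$, and $z\mapsto L_z$ is a bijection from $C$ onto the set of leaves.
\item[(c)] Let $p\in L_z$ and $R=\Psi_z^{-1}(p)$. For $c\in R$ and $v\in T_z\Sigma$, put $\Xi_z(c,v)=\Psi(c,\cdot)_*v\in\nu_pL_z$. Then $R$ is connected, and the sets $\Xi_z(R\times\{v\})$ are the leaves of an isoparametric foliation of $\nu_pL_z$ whose Weyl group is the stabilizer $W_z$. If $v$ is regular for $W_z$, then $\Xi_z(\cdot,v)$ is an embedding of $R$ with normal spaces $\Xi_z(\{c\}\times T_z\Sigma)$.
\end{itemize}
\end{theorem}

A map $\Psi$ satisfying (a)--(c) will be called a \emph{parametrization}. The fibers $R$ of $\Psi_z$ are the \emph{residues} at $z$, and the foliation in (c) is the \emph{slice} at $p$. We will also use the obvious parametrization of $P\times\F_0$, where $\F_0$ is an isoparametric foliation of a sphere and $P$ is any compact manifold, possibly disconnected.

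Unless otherwise stated, we assume that $q\geq 2$ and that the parametrization is \emph{spherical}. This means that $\Sigma=S^q$ is the unit sphere of $\g{a}=\R^{q+1}$ and that $W\subset\mathrm{O}(\g{a})$. The metric $g$ is an arbitrary $W$-invariant metric on $S^q$. For each reflection in $W$ we choose a unit vector $\alpha\in\g{a}$ normal to its hyperplane, call it a \emph{root}, and write $\alpha(a)=\langle\alpha,a\rangle$. The mirror $S^q\cap\ker\alpha$ is connected, and it is totally geodesic for $g$.

\subsection{Root distributions}\label{subsec:roots}

For $X\in T_cL$, let $K_X(z)=(\Psi_z)_*X$. This vector field along $\Psi(c,\cdot)$ is a Jacobi field along every geodesic of $(S^q,g)$. By polarizing the Jacobi equation and using the Ricci identity, we see that the covariant Hessian of $K_X$ vanishes wherever $K_X$ does. Define
\[
E_\alpha(c)=\{X\in T_cL: K_X \text{ vanishes on the mirror of }\alpha\}.
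\]
Let $X\in E_\alpha(c)$, and let $n$ be a $g$-unit normal field of the mirror. Then the covariant derivative $D_nK_X$ is parallel along the mirror. We denote its constant length by $|X|$.

For $z\in S^q$ and $a\in\g{a}$, we put
\[
\A=\bigoplus_\alpha E_\alpha,\qquad \A_z=\bigoplus_{\alpha(z)=0}E_\alpha,\qquad \E=\g{a}\oplus\A,\qquad \E_z=\g{a}\oplus\A_z .
\]
These are abstract orthogonal sums over $L$. Let $\rho\colon\A\to TL$ be the sum of the inclusions, and let $\theta_a$ be the endomorphism of $\A$ that multiplies $E_\alpha$ by $\alpha(a)$.

\begin{lemma}\label{lemma:roots}
For each $z\in S^q$ we have:
\begin{itemize}
\item[(i)] $\rho$ maps $\A_z$ isomorphically onto $\ker(\Psi_z)_*$. On a residue $R=\Psi_z^{-1}(p)$, the $E_\alpha$ with $\alpha(z)=0$ are the curvature distributions of the slice.
\item[(ii)] For $c\in R$, define a linear map $j_c\colon\E_z(c)\to\R z\oplus\nu_pL_z$ by
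\[
j_c(z)=z,\qquad j_c(v)=\Xi_z(c,v)\quad(v\perp z),\qquad j_c(X)=\partial_X\Xi_z(\cdot,\alpha)\quad(X\in E_\alpha).
\]
There is an inner product on $\R z\oplus\nu_pL_z$ for which the slice is still isoparametric and every $j_c$ is an isometry. Moreover,
\begin{equation}\label{eq:j}
\partial_X\,j(a)=j(\theta_aX)\qquad\text{for all } a\in\g{a},\ X\in\A_z .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
If $X\in T_cR$, then $K_X(z)=0$ and $D_vK_X=\partial_X\Xi_z(\cdot,v)$ for all $v\in T_zS^q=z^\perp$. Now $X$ lies in the curvature distribution with focal hyperplane $z^\perp\cap\ker\alpha$ if and only if $\partial_X\Xi_z(\cdot,v)=0$ for all $v$ in this hyperplane. By the Jacobi equation along the geodesics of the mirror that start at $z$, this holds if and only if $X\in E_\alpha(c)$. This proves (i) and \eqref{eq:j}.

Both $g_z$ and the standard inner product on $z^\perp$ are $W_z$-invariant. So the fixed space of $W_z$ and its nontrivial irreducible summands are mutually orthogonal for both inner products, and these are proportional on each nontrivial summand. The slice is the product of the corresponding factors. Hence we can rescale each nontrivial factor of $\nu_pL_z$, and change the inner product on the trivial factor, so that $\Xi_z(c,\cdot)$ becomes isometric for the standard inner product. We declare $z$ to be a unit vector orthogonal to $\nu_pL_z$.

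For $X\in E_\alpha(c)$, the vectors $j_c(X)$ and $j_c(\alpha)$ lie in the same factor. The quotient of their lengths is $|X|$ before the rescaling, and hence also after it. Since the curvature distributions are orthogonal to each other and to the normal space, $j_c$ is an isometry.
\end{proof}

By taking $z$ generic in a mirror, we see that $E_\alpha$ is a smooth integrable subbundle of $TL$ of rank $m_\alpha$. We call its leaves the \emph{$\alpha$-spheres}. The map $j(\alpha)$ identifies each of them isometrically with a unit sphere. The bundle $\E$ has rank $N+1$, where
\[
N=q+\sum_\alpha m_\alpha .
\]

\subsection{The bracket and the connection}\label{subsec:conn}

Since $q\geq 2$, any two roots $\alpha$, $\beta$ have a common zero $z\in S^q$. So the Lie bracket of sections $X$ of $E_\alpha$ and $Y$ of $E_\beta$ is a section of $\ker(\Psi_z)_*\cong\A_z$. A generic choice of $z$ shows that it only has components in those $E_\gamma$ with $\gamma\in\R\alpha+\R\beta$. In particular, this section $[X,Y]$ of $\A$ does not depend on $z$. By additivity we obtain a skew-symmetric bracket on the sections of $\A$, which satisfies
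\[
\rho[X,Y]=[\rho X,\rho Y],\qquad [X,fY]=f[X,Y]+(\partial_{\rho X}f)Y .
\]
It depends only on the distributions $E_\alpha$, and not on their metrics.

\begin{proposition}\label{prop:connection}
There is a unique operator $\nabla$ that assigns a section $\nabla_Xe$ of $\E$ to sections $X$ of $\A$ and $e$ of $\E$, is tensorial in $X$, is additive in $e$, and satisfies
\begin{equation}\label{eq:flat}
j(\nabla_Xe)=\partial_X\,j(e)
\end{equation}
on every residue at $z$, whenever $X$ takes values in $\A_z$ and $e$ takes values in $\E_z$.

This operator is metric, it satisfies $\nabla_X(fe)=f\nabla_Xe+(\partial_{\rho X}f)e$, and
\begin{equation}\label{eq:torsion}
\nabla_Xa=\theta_aX,\qquad \nabla_X\theta_aY-\nabla_Y\theta_aX=\theta_a[X,Y]\qquad\text{for all } a\in\g{a}.
\end{equation}
On each residue it is determined by the distributions $E_\alpha$ tangent to that residue and by their metrics.
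\end{proposition}

\begin{proof}
For fixed $z$, use \eqref{eq:flat} to define $\nabla$ on $\A_z\times\E_z$. This partial operator is metric by Lemma~\ref{lemma:roots}(ii), and it satisfies \eqref{eq:torsion} by \eqref{eq:j}. Let $X$ be a section of $E_\alpha$, and let $Y$ be a section of $E_\beta$. Then
\[
\nabla_XY=\begin{cases}\theta_a[X,Y], & \text{if }\beta\neq\alpha, \text{ where } \alpha(a)=0,\ \beta(a)=1,\\[2pt]
\nabla^{S}_XY-\langle X,Y\rangle\alpha, & \text{if }\beta=\alpha,\end{cases}
\]
where $\nabla^S$ is the Levi-Civita connection of the $\alpha$-spheres. These formulas do not involve $z$. Since any two roots have a common zero, the partial operators fit together into an operator $\nabla$ that satisfies \eqref{eq:torsion} and the Leibniz rule.

It remains to check that $\partial_X\langle Y,Z\rangle=\langle\nabla_XY,Z\rangle+\langle Y,\nabla_XZ\rangle$, for a section $Z$ of $E_\gamma$, when $\alpha$, $\beta$, $\gamma$ have no common zero. In that case they are linearly independent, and the formulas above show that all three terms vanish.
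\end{proof}

Since $\rho$ preserves brackets, the expressions
\[
\Rc(X,Y)=\nabla_X\nabla_Y-\nabla_Y\nabla_X-\nabla_{[X,Y]},\qquad J(X,Y,Z)=[X,[Y,Z]]+[Y,[Z,X]]+[Z,[X,Y]]
\]
are tensors. The endomorphism $\Rc(X,Y)$ of $\E$ is skew-symmetric, and $\rho J=0$. The next observation is the key to both Main Theorems.

\begin{corollary}\label{cor:flat}
If $X,Y,Z\in\A_z$ and $e\in\E_z$, then $\Rc(X,Y)e=0$ and $J(X,Y,Z)=0$. Hence $\Rc=0$ if $q\geq 3$, and also if $q=2$ and the roots do not span $\g{a}$.

In any case, the parallel transport of $\E$ around an $\alpha$-sphere of dimension one is trivial.
\end{corollary}

\begin{proof}
The first claim follows from \eqref{eq:flat} and the Jacobi identity for vector fields on a residue. Under either hypothesis of the second claim, any three roots have a common zero in $S^q$. For the last claim, note that $\E$ is the sum of the $\E_z$ with $\alpha(z)=0$, and that $j$ gives a parallel trivialization of each of them along the circle.
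\end{proof}

\section{Comparison of polar foliations}\label{sec:comparison}

Our aim in this section is to show that a map between regular leaves that respects the root distributions extends smoothly across the singular leaves. No relation between the metrics of the two ambient manifolds is needed.

\begin{proposition}\label{prop:comparison}
Let $\Psi'\colon L'\times S^q\to M'$ and $\Psi\colon L\times S^q\to M$ be spherical parametrizations with the same group $W$. Let $\varphi\colon L'\to L$ be a submersion. Assume that $\varphi_*$ maps each $E'_\alpha$ isometrically onto $E_\alpha$, and that, for every $z$, the map $\varphi$ takes each residue at $z$ diffeomorphically onto a residue at $z$. Then
\[
f(\Psi'(c,z))=\Psi(\varphi(c),z),\qquad c\in L',\ z\in C,
\]
defines a smooth submersion $f\colon M'\to M$.
\end{proposition}

\begin{proof}
The map $f$ is well defined by Theorem~\ref{th:known}(b) and the assumption on the residues. Fix $z\in C$. The restriction of $f$ to $L'_z$ is a submersion into $L_z$. We will describe $f$ on a tubular neighborhood of $L'_z$.

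Let $R'$ be the residue over $p'\in L'_z$. By Proposition~\ref{prop:connection}, $\varphi$ identifies the bundles $\E_z$ over $R'$ and over $\varphi(R')$ together with their connections, for which $j'$ and $j$ are parallel trivializations. So there is a linear isomorphism $\lambda\colon\nu_{p'}L'_z\to\nu_{f(p')}L_z$ such that
\[
\lambda\,\Xi'_z(c,v)=\Xi_z(\varphi(c),v)\qquad\text{for all } c\in R',\ v\in z^\perp .
\]
The vectors $\Xi'_z(c,v)$ span $\nu_{p'}L'_z$, and $\Psi'_z$ has a local section through every $c$. Therefore $\lambda$ is a smooth bundle map.

Let $\exp'_z$ and $\exp_z$ be the exponential maps at $z$ of the two metrics on $S^q$. The map $h=\exp_z^{-1}\circ\exp'_z$ is defined near $0\in z^\perp$, is $W_z$-equivariant, and satisfies $h(v)=v+O(|v|^2)$. Let $I_1,\dots,I_q$ be basic polynomial invariants of $W_z$ on $z^\perp$. Their gradients generate the equivariant polynomial maps as a module over the invariants \cite{So63}. By the smooth versions of invariant theory \cite{Sc75}, \cite{Po76}, there are smooth functions $\psi_i$ such that, near $0$,
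\[
h=\sum_{i=1}^q\psi_i(I_1,\dots,I_q)\grad I_i .
\]

By Terng's version of the Chevalley theorem \cite{Te85}, every $W_z$-invariant polynomial $I$ on $z^\perp$ defines a polynomial $U$ on each fiber of $\nu L'_z$ by $U(\Xi'_z(c,v))=I(v)$. This function is smooth on the total space. Indeed, it is smooth on the set of regular vectors, where $\Xi'_z$ is a local diffeomorphism, and it is then recovered from finitely many of its values in each fiber by interpolation. In particular, the inner products of Lemma~\ref{lemma:roots}(ii) form a smooth bundle metric. Taking fiberwise gradients with respect to it, we obtain a smooth map
\[
\hat h=\sum_{i=1}^q\psi_i(U_1,\dots,U_q)\grad U_i
\]
near the zero section of $\nu L'_z$. It satisfies $\hat h(\Xi'_z(c,v))=\Xi'_z(c,h(v))$, and hence $\hat h(x)=x+O(|x|^2)$.

Every short normal vector of $L'_z$ has the form $x=\Xi'_z(c,v)$ with $\exp'_zv\in C$. Since sections are totally geodesic,
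\[
f(\exp x)=\Psi(\varphi(c),\exp'_zv)=\Psi(\varphi(c),\exp_zh(v))=\exp\bigl(\lambda\,\hat h(x)\bigr).
\]
Thus $f$ is smooth near $L'_z$, and its differential is onto at the points of $L'_z$.
\end{proof}

\section{Developing a polar foliation into a sphere}\label{sec:developing}

Throughout this section, $\F$ is a polar foliation of spherical type and codimension $q\geq 2$ on a compact simply connected manifold $M$, and we assume that $\Rc=0$. We first integrate the connection (\S\ref{subsec:frames}) and then reconstruct $M$ (\S\ref{subsec:structure}).

\subsection{Parallel frames}\label{subsec:frames}

The following lemma will control all the coverings that appear.

\begin{lemma}\label{lemma:cover}
Let $R$ be a compact connected isoparametric submanifold of a Euclidean space. A connected covering of $R$ is trivial if all lifts of the one-dimensional curvature spheres of $R$ are closed.
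\end{lemma}

\begin{proof}
The regular set of the parallel foliation is the product of $R$ and an open chamber. Its complement is a finite union of submanifolds of codimension at least two. Those of codimension two correspond to the walls of multiplicity one, and their meridians are curvature circles. Hence the conjugates of the curvature circles generate $\pi_1(R)$.
\end{proof}

Put $V=\R^{N+1}$. Let $\varphi\colon\B\to L$ be the principal $\mathrm{O}(V)$-bundle of all linear isometries $u\colon\E(c)\to V$. Since $\nabla$ is metric, each $X\in\A(c)$ has a unique lift $\tilde X\in T_u\B$ such that $\varphi_*\tilde X=\rho X$ and
\[
\partial_{\tilde X}\,u(e)=u(\nabla_Xe)\qquad\text{for all sections } e \text{ of }\E .
\]
In particular,
\begin{equation}\label{eq:develop}
\partial_{\tilde X}\,u(a)=u(\theta_aX)\qquad\text{for all } a\in\g{a}.
\end{equation}
Fix a point $a_0$ in the interior of $C$. As $\theta_{a_0}$ is invertible, the map $X\mapsto\tilde X$ is injective, even where $\rho$ is not. Its image is an $\mathrm{O}(V)$-invariant distribution of constant rank on $\B$. The condition $\Rc=0$ says that $[\tilde X,\tilde Y]$ is the lift of $[X,Y]$. So this distribution is tangent to a foliation $\mathcal{L}$ of $\B$.

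\begin{lemma}\label{lemma:leaf}
Let $\Lambda$ be a leaf of $\mathcal{L}$. Then:
\begin{itemize}
\item[(i)] The map $x(u)=u(a_0)$ embeds $\Lambda$ as a compact isoparametric submanifold of $V$, with normal spaces $u(\g{a})$.
\item[(ii)] The map $(u,z)\mapsto u(z)$ is a spherical parametrization of the corresponding isoparametric foliation of $S^N$. Its Weyl group is $W$, and its root distributions are the lifts of the $E_\alpha$, with the same metrics.
\item[(iii)] $\varphi$ maps each residue of $\Lambda$ at $z$ diffeomorphically onto a residue of $L$ at $z$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:develop}, $x$ is an immersion with tangent spaces $u(\A)$. For each $a\in\g{a}$, the normal field $u(a)$ is parallel, and its shape operator is $-\alpha(a)/\alpha(a_0)$ times the identity on $u(E_\alpha)$. So the immersion is isoparametric, and its focal hyperplanes are the $u(\ker\alpha)$. The induced metric is complete, because $\Lambda$ is a leaf of a foliation of a compact manifold and the metric is defined on all leaves at once.

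Every connected isoparametric submanifold is contained in a complete embedded one \cite[Th.~3.4]{Te87}. Hence $x$ is a covering onto an isoparametric submanifold, which is compact since it lies in $S^N$. By the last claim of Corollary~\ref{cor:flat}, the lift to $\Lambda$ of an $\alpha$-sphere of dimension one closes up after length $2\pi$. By \eqref{eq:develop}, its image under $x$ runs once around a curvature circle. Lemma~\ref{lemma:cover} now gives (i), and (ii) follows from \eqref{eq:develop}.

A residue of $\Lambda$ at $z$ is a leaf of the lift of $\A_z$. Since $\rho$ is injective on $\A_z$, it covers a residue of $L$. This covering is trivial, again by Corollary~\ref{cor:flat} and Lemma~\ref{lemma:cover}.
\end{proof}

\subsection{The structure theorem}\label{subsec:structure}

In view of Corollary~\ref{cor:flat}, the first part of the next result implies Main Theorem~\ref{main2}.

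\begin{theorem}\label{th:structure}
If $\Rc=0$, then the conclusion of Main Theorem~\ref{main2} holds.

If moreover $\rho$ is surjective, then $d(\F)\in\{0,1,3\}$, and $(M,\F)$ is foliated diffeomorphic to a polar foliation on a sphere, a complex projective space, or a quaternionic projective space, respectively.
\end{theorem}

\begin{proof}
Let $I\colon\g{a}\to\R^{q+1}$ be given by basic invariants of $W$. For $u\in\B$, Lemma~\ref{lemma:leaf} and \cite{Te85} provide a unique polynomial map $U_u\colon V\to\R^{q+1}$ such that $U_u(u'(a))=I(a)$ for all $a\in\g{a}$ and all $u'$ in the leaf of $u$. We have $U_{ku}=U_u\circ k^{-1}$ for $k\in\mathrm{O}(V)$. Moreover, $U_u$ depends smoothly on $u$. Indeed, it is determined by its values at finitely many points $u'(a)$, and each $u'$ is obtained from $u$ by a composition of flows of fields $\tilde X$.

We claim that all the maps $U_u$ lie in one $\mathrm{O}(V)$-orbit. By the classification of isoparametric foliations (see \cite{Th91}, \cite{Mi13}, \cite{Ch20}, and the references there), $S^N$ has only finitely many of them up to congruence. A foliation determines $U_u$ up to congruence and a symmetry of the Coxeter diagram. So the maps $U_u$ lie in finitely many compact orbits, and the claim follows because $L$ is connected.

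If $\rho$ is surjective, the classification is not needed here. In that case the restriction of $\varphi$ to a leaf $\Lambda$ is a submersion from a compact manifold, and so it is onto. Thus $\mathrm{O}(V)$ permutes the leaves of $\mathcal{L}$ transitively.

Fix one of these maps, say $U_0$. Let $\F_0$ be the foliation of $S^N$ by its level sets, and let $H\subset\mathrm{O}(V)$ be its stabilizer. Then $\B_0=\{u:U_u=U_0\}$ is a principal $H$-bundle over $L$, and it is a union of leaves of $\mathcal{L}$. The map $x$ takes each of these leaves diffeomorphically onto the same regular leaf $L_0$ of $\F_0$. So $\mathcal{L}$ is a flat connection with trivial holonomy on the bundle $x\colon\B_0\to L_0$. Therefore $\B_0\cong P\times L_0$, where the leaf space $P=\B_0/\mathcal{L}$ is a compact $H$-manifold.

The map
\[
\Psi'\colon\B_0\times S^q\to P\times S^N,\qquad \Psi'(u,z)=([u],u(z)),
\]
is an $H$-equivariant spherical parametrization of $P\times\F_0$. By Lemma~\ref{lemma:leaf}, Proposition~\ref{prop:comparison} applies to $\varphi\colon\B_0\to L$. We obtain an $H$-invariant submersion $f$ from $P\times S^N$ onto $M$, under which the leaves of $P\times \F_0$ are the preimages of the leaves of $\F$.

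Suppose that $\Psi'(u,z)$ and $\Psi'(u',z)$, with $z\in C$, have the same image under $f$. Then $\varphi(u)$ and $\varphi(u')$ lie in the same residue at $z$. By Lemma~\ref{lemma:leaf}(iii), we can move $u'$ in its residue until $\varphi(u')=\varphi(u)$, and then $u'\in Hu$. So the fibers of $f$ are the $H$-orbits. If $k\in H$ fixes $\Psi'(u,z)$, then $ku$ and $u$ lie in the same residue and over the same point of $L$. Hence $k=1$, again by Lemma~\ref{lemma:leaf}(iii). Thus $f$ is a principal $H$-bundle. As $M$ is simply connected, we can replace $H$ by its identity component and $P$ by one of its components. This proves the first part.

If $\rho$ is surjective, then $H$ is transitive on $P$. Hence $M\cong S^N/G$, where the isotropy group $G$ acts freely and linearly on $S^N$ and preserves each leaf of $\F_0$. This group is connected since $M$ is simply connected, and $\dim G=N-\dim M=d(\F)$. A compact connected group acting freely and linearly on a sphere is trivial, $\mathrm{U}(1)$, or $\mathrm{Sp}(1)$, and in the last two cases the action is a Hopf action. The sections of $\F_0$ are horizontal and totally geodesic, so $\F_0$ projects to a polar foliation of the symmetric space $S^N/G$.
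\end{proof}

\section{Positive curvature}\label{sec:positive}

Here we check that Theorem~\ref{th:structure} applies in positive curvature. We use two known results.
\begin{itemize}
\item (Wilking \cite{Wi07}) Along a complete geodesic in an $n$-manifold of nonnegative curvature, an $(n-1)$-dimensional space of normal Jacobi fields with self-adjoint Riccati operator is spanned by its parallel fields together with its fields that vanish somewhere.
\item (Fang, Grove, and Thorbergsson \cite[\S2]{FGT17}) A compact simply connected manifold of positive curvature, with a nontrivial group of isometries generated by reflections, is equivariantly diffeomorphic to a sphere with a linear action.
\end{itemize}

\begin{proposition}\label{prop:positive}
Let $\F$ be a polar foliation of codimension $q\geq2$ on a compact simply connected manifold of positive curvature, with regular leaves of positive dimension. Then $\F$ is of spherical type and $\rho$ is surjective.
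\end{proposition}

\begin{proof}
Take $\Psi$ as in Theorem~\ref{th:known}, a point $c\in L$, and a geodesic $\gamma$ of $\Sigma$ that starts at a regular point. Along its image under $\Psi(c,\cdot)$, consider the normal Jacobi fields that come from variations through geodesics perpendicular to the initial leaf. They form a space with self-adjoint Riccati operator. This space is the sum of the fields $K_X\circ\gamma$, $X\in T_cL$, which are normal to the section, and the fields that are tangent to the section and vanish at the initial point.

If a field of this space vanishes somewhere, then so do both of its summands. No nonzero field is parallel, since the curvature is positive. By Wilking's theorem, $T_cL$ is spanned by the kernels of the maps $(\Psi_z)_*$.

In particular, there are singular leaves, and so $W$ is nontrivial. The manifold $\Sigma$ is compact and positively curved, so $\F$ is of spherical type. Lemma~\ref{lemma:roots}(i) now shows that $\rho$ is surjective.
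\end{proof}

Proposition~\ref{prop:positive}, Corollary~\ref{cor:flat}, and Theorem~\ref{th:structure} prove Main Theorem~\ref{main1} for $q\geq 3$.

They also give the unnumbered theorem of the introduction. The condition $b_2(M)\neq0$ singles out $\C P^n$. The model foliation is irreducible because its Weyl group is, and by \cite{DV16} it is homogeneous if $n+1$ is prime.

\section{Codimension two}\label{sec:two}

Let $(M,\F)$ be as in Proposition~\ref{prop:positive}, with $q=2$. Then $\D=\ker\rho$ is a vector bundle of rank $d=d(\F)$. By Lemma~\ref{lemma:roots}(i), $\D\cap\A_z=0$ for all $z$, which means that $\theta_z$ is injective on $\D$.

If $\Rc=0$, Theorem~\ref{th:structure} applies. Otherwise $W$ has rank three, by Corollary~\ref{cor:flat}. The type $H_3$ is impossible, since a slice would contain an isoparametric hypersurface of a sphere with five principal curvatures, contrary to M\"unzner's theorem \cite{Mu80}. So $W$ is of type $A_3$, of type $C_3$, or reducible. We show in \S\ref{subsec:defect} that $\Rc\neq0$ forces $d\geq 4$. Then we deal with the type $A_3$ in \S\ref{subsec:A3}, and with reducible groups in \S\ref{subsec:reducible}.

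\subsection{Curvature and defect}\label{subsec:defect}

The usual proof of the first Bianchi identity, applied to \eqref{eq:torsion}, gives
\begin{equation}\label{eq:bianchi}
\Rc(X,Y)\theta_aZ+\Rc(Y,Z)\theta_aX+\Rc(Z,X)\theta_aY=\theta_aJ(X,Y,Z).
\end{equation}

\begin{proposition}\label{prop:defect}
If $\Rc\neq0$, then $d\geq 4$.
\end{proposition}

\begin{proof}
We work at one point of $L$. Let $X\in E_\alpha$ and $Y\in E_\beta$ with $\alpha\neq\beta$, and let $z$ be a common zero of $\alpha$ and $\beta$. Put $\D_{XY}=J(X,Y,\A)\subset\D$. The endomorphism $\Rc(X,Y)$ vanishes on $\E_z$, whose orthogonal complement is $\theta_z\A$. By \eqref{eq:bianchi},
\begin{equation}\label{eq:image}
\Rc(X,Y)\theta_zZ=\theta_zJ(X,Y,Z)\qquad\text{for all } Z\in\A .
\end{equation}
So the image of $\Rc(X,Y)$ is $\theta_z\D_{XY}$.

Let $Z\in E_\gamma$, with $\alpha$, $\beta$, $\gamma$ linearly independent, and let $z'$ be a common zero of $\beta$ and $\gamma$. Then \eqref{eq:image}, applied to $Y$ and $Z$, gives
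\begin{equation}\label{eq:cyclic}
\alpha(z')\,\Rc(Y,Z)X=\theta_{z'}J(X,Y,Z),\qquad\text{with }\alpha(z')\neq0 .
\end{equation}
Taking the inner product with $X$, we get $\langle J(X,Y,Z),X\rangle=0$. If the three roots are dependent, then $J(X,Y,Z)=0$. Therefore the linear form $\langle\cdot,X\rangle$ vanishes on $\D_{XY}$, and by symmetry so does $\langle\cdot,Y\rangle$.

Now choose $X\in E_\alpha$ and $Y\in E_\beta$ with $\Rc(X,Y)\neq0$. Corollary~\ref{cor:flat} implies $\alpha\neq\beta$. A nonzero skew-symmetric map has rank at least two, so $\dim\D_{XY}\geq2$. Choose $Z\in E_\gamma$ with $J(X,Y,Z)\neq 0$. By \eqref{eq:cyclic} we have $\Rc(Y,Z)X\neq0$, so $X$ is not orthogonal to the image $\theta_{z'}\D_{YZ}$ of $\Rc(Y,Z)$. Hence $\langle\cdot,X\rangle$ does not vanish on $\D_{YZ}$, whereas $\langle\cdot,Y\rangle$ does. The same holds with $X$ and $Y$ interchanged.

So these two linear forms are independent on $\D$, and both vanish on $\D_{XY}$. Thus $d\geq 4$.
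\end{proof}

We will also need to differentiate sections of $\D$. If $s$ is such a section, then $[X,s]$ is again a section of $\D$, and it is tensorial in $X$. This defines a connection on $\D$ along each $\alpha$-sphere. We write $s_\alpha$ for the component of $s$ in $E_\alpha$.

\begin{lemma}\label{lemma:killing}
Let $S$ be an $\alpha$-sphere with $m_\alpha\geq2$. Then $\D|_S$ is trivialized by parallel sections. If $s$ is a parallel section, we have:
\begin{itemize}
\item[(i)] $|\theta_as|$ is constant on $S$ whenever $\alpha(a)=0$.
\item[(ii)] If $\alpha$ is orthogonal to all other roots, then $s_\alpha$ is a Killing field of $S$.
\end{itemize}
\end{lemma}

\begin{proof}
Up to sign, the curvature of this connection is $J(X,X',s)$ with $X,X'\in E_\alpha$. It vanishes by Corollary~\ref{cor:flat}, and $S$ is simply connected. This proves the first claim.

Since $\rho s=0$, the operator $\nabla_s$ is a skew-symmetric endomorphism of $\E$. If $s$ is parallel, \eqref{eq:torsion} gives $\nabla_X\theta_as=\alpha(a)\nabla_sX$ for $X\in E_\alpha$. This implies (i). In the situation of (ii) we have $\theta_\alpha s=s_\alpha$, and so $\langle\nabla^S_Xs_\alpha,X\rangle=\langle\nabla_sX,X\rangle=0$.
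\end{proof}

\subsection{The type $A_3$}\label{subsec:A3}

The argument in this case uses the description of Euler classes of curvature distributions given by Hsiang, Palais, and Terng \cite{HPT88}.

\begin{proposition}\label{prop:A3}
If $W$ is of type $A_3$, then $d\leq 3$, and hence $\Rc=0$.
\end{proposition}

\begin{proof}
All multiplicities are equal to some $m$, which lies in $\{1,2,4,8\}$ by Cartan's classification of the slices of type $A_2$. Let $\alpha_1,\alpha_2,\alpha_3$ be the simple roots, and let $z$ be a common zero of $\alpha_2$ and $\alpha_3$. We have an exact sequence
\begin{equation}\label{eq:sequence}
0\to\D\to E_{\alpha_1}\oplus E_{\alpha_1+\alpha_2}\oplus E_{\alpha_1+\alpha_2+\alpha_3}\to\Psi_z^*TL_z\to0 .
\end{equation}
So $d\leq 3m$, and we may assume that $m$ is even. We will show that $d=0$ in this case. The singular set of $\F$ has codimension at least three, so $L$ is simply connected and all bundles are orientable. We use rational cohomology.

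Let $\pi_i$ be the fibration of $L$ by $\alpha_i$-spheres, let $\sigma_i$ be its fiberwise antipodal map, and let $x_i$ be the Euler class of $E_{\alpha_i}$. Put $\delta_i=\pi_i^*\pi_{i*}$, where $\pi_{i*}$ is integration along the fibers. This operator lowers degrees by $m$. Since $\delta_ix_i=2$, the classes $1$ and $x_i$ form a basis of $H^*(L)$ over the cohomology of the base. As $\sigma_i^*x_i=-x_i$, we get
\[
\sigma_i^*y=y-x_i\,\delta_iy,\qquad \delta_i(yy')=(\delta_iy)\,y'+(\sigma_i^*y)\,\delta_iy' .
\]

The Euler numbers $\delta_ix_j$ can be computed in slices of rank two. By \cite{HPT88}, for $i\neq j$ they vanish if the nodes $i$, $j$ are not adjacent, and otherwise $\delta_ix_j=\delta_jx_i=\pm1$. Since the diagram is a tree, we can choose the orientations so that $(\delta_ix_j)$ is the Cartan matrix. The same slices show that $\sigma_i$ permutes the root distributions as the $i$-th simple reflection permutes the mirrors. Hence the middle term of \eqref{eq:sequence} has Euler class $\pm y$, where
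\[
y=x_1(x_1+x_2)(x_1+x_2+x_3).
\]
The rules above give
\begin{align*}
\delta_1y&=(x_1+x_2)(x_1+x_2+x_3)+x_2(x_2+x_3),\\
\delta_2\delta_1y&=x_1+2x_2+3x_3,\\
\delta_3\delta_2\delta_1y&=4 .
\end{align*}

On the other hand, by Lemma~\ref{lemma:killing}, $\D$ is a pullback under each $\pi_i$. So every $\delta_i$ commutes with multiplication by the Euler class $e(\D)$. Then \eqref{eq:sequence} yields
\[
4=\pm\, e(\D)\;\delta_3\delta_2\delta_1\,e(\Psi_z^*TL_z).
\]
The last factor has degree $-d$. Therefore $d=0$.
\end{proof}

\subsection{Reducible Weyl groups}\label{subsec:reducible}

We will use the classification of regular Riemannian foliations of round spheres, due to Gromoll, Grove, Wilking, and Lytchak; see \cite{LW16}. It implies that such a foliation of $S^n$, with leaves of dimension $k$ and $4\leq k<n$, is the Hopf fibration $S^{15}\to S^8$.

\begin{proposition}\label{prop:cayley}
If $W$ is reducible and $\Rc\neq0$, then $d=7$, and $(M,\F)$ is foliated diffeomorphic to a polar foliation on $\OO P^2$.
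\end{proposition}

\begin{proof}
Since $W$ is reducible of rank three, there is a root $\omega$ orthogonal to all the others. We also regard $\omega$ as a point of $S^2$, so that $\A=E_\omega\oplus\A_\omega$. By Proposition~\ref{prop:defect}, $d\geq4$.

\emph{Step 1. The leaf $L_\omega$ is a point.}
Let $S$ be an $\omega$-sphere. As $\rho$ is surjective, the restriction of $\Psi_\omega$ to $S$ is a submersion onto $L_\omega$. Its vertical spaces are $\{s_\omega:s\in\D\}$, and they have dimension $d$ because $\D\cap\A_\omega=0$. In particular $m_\omega\geq d$. By Lemma~\ref{lemma:killing}(ii), the vertical distribution is spanned by Killing fields, and so it defines a Riemannian foliation of $S$.

If $d<m_\omega$, this foliation is the Hopf fibration of $S^{15}$. But no nonzero Killing field is tangent to the fibers of that fibration, since its symmetry group $\mathrm{Spin}(9)$ acts almost effectively on $S^8$. Hence $d=m_\omega$, and $L_\omega$ is a point $p$.

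Thus $L$ is a single residue at $\omega$, and $\rho$ identifies $\A_\omega$ with $TL$. Write $\Xi=\Xi_\omega$. Let $\mathbb{S}$ be the unit sphere of $T_pM$ for the inner product of Lemma~\ref{lemma:roots}(ii). The sets $\Xi(L\times\{v\})$, for unit vectors $v\perp\omega$, form an isoparametric foliation of codimension one of $\mathbb{S}$.

\emph{Step 2. The sets $\Xi(S\times\{v\})$, where $S$ runs over the $\omega$-spheres, are the fibers of a Hopf fibration of $\mathbb{S}=S^{15}$.}
These sets clearly foliate the regular part of $\mathbb{S}$. Let $v\perp\omega$ be a unit vector with $\alpha(v)=0$ for a root $\alpha\neq\omega$. The focal submanifold $\Xi(L\times\{v\})$ is the quotient of $L$ by the $\alpha$-spheres, and $\Xi(\cdot,\alpha)$ identifies $L$ with its unit normal bundle in $\mathbb{S}$.

The slices at a common zero of $\omega$ and $\alpha$ are reducible. So the leaves of $E_\omega\oplus E_\alpha$ are Riemannian products of an $\omega$-sphere and an $\alpha$-sphere. Hence $E_\omega$ descends to the focal submanifold, and it is locally spanned by vector fields whose flows map $\alpha$-spheres isometrically onto $\alpha$-spheres. Such fields extend to linear, and thus smooth, vector fields on the normal bundle. It follows that our sets form a smooth $d$-dimensional foliation $\mathcal{G}$ of all of $\mathbb{S}$.

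For regular $v$, the map $Y\mapsto\theta_vY$ is an isometry from $\A_\omega\cong TL$, with the metric induced by $\Xi(\cdot,v)$, onto $\theta_v\A$. It identifies the normal bundle $TL/E_\omega=\A/(E_\omega+\D)$ with $\theta_v\A/\theta_v\D$. If $X$ is a section of $E_\omega$, then $\theta_vX=0$, and \eqref{eq:torsion} gives $\theta_v[X,Y]=\nabla_X\theta_vY$. So the Bott connection is induced by the metric connection $\nabla_X$, which preserves $\theta_v\A$ and $\theta_v\D$.

The regular part of $\mathbb{S}$ is the product of $L$ and an interval, with orthogonal factors, and $\mathcal{G}$ is constant along the interval. Therefore $\mathcal{G}$ is Riemannian on the regular part, and by continuity on $\mathbb{S}$. Since $4\leq d<\dim\mathbb{S}$, it is the Hopf fibration of $S^{15}$, and $d=7$.

\emph{Step 3. The model.}
Normalize $\OO P^2$ to have curvature between $1$ and $4$. Identify $T_pM$ isometrically with a tangent space $T_o\OO P^2$, in such a way that the leaves of $\mathcal{G}$ are the unit spheres of the Cayley lines through $o$. Define
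\[
\Psi'(c,\cos t\;\omega+\sin t\;v)=\exp_o\bigl(t\,\Xi(c,v)\bigr),\qquad v\perp\omega,\ |v|=1 .
\]
The planes $\Xi(\{c\}\times\omega^\perp)$ are orthogonal to $\mathcal{G}$. So they are tangent to totally geodesic real projective planes of curvature one, and $\Psi'$ is a smooth map on $L\times S^2$.

In normal coordinates at $o$, the sets $\Psi'(L\times\{z\})$ are the leaves of the slice at $p$. On the polar line $S^8$ of $o$, they are the images of these leaves under the Hopf map. Near the polar line, they are the restrictions to those images of the distance sphere bundles. Thus they form a singular foliation $\F'$ of $\OO P^2$. The fields $K'_X$ are Jacobi fields that vanish at $o$, with derivative orthogonal to the corresponding real projective plane, and so they stay orthogonal to it. The two local descriptions also show that every normal vector of a leaf is tangent to one of these planes. Hence $\F'$ is a polar foliation, with parametrization $\Psi'$ and Weyl group $W$.

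The two foliations have the same slice at $\omega$. So $E'_\alpha=E_\alpha$ for $\alpha\neq\omega$, with the same metrics. Moreover $E'_\omega=E_\omega$, because both are tangent to $\mathcal{G}$. Therefore they have the same residues, the same bracket, and the same bundle $\D$.

It remains to compare the metrics $|\cdot|$ and $|\cdot|'$ on an $\omega$-sphere $S$. Each Cayley line is a round sphere, so $|\cdot|'$ is the metric of $S$ as a Hopf fiber. That is, $|X|'$ is the length of $\partial_X\Xi(\cdot,v)$. For $s\in\D$ we have $\rho s=0$, and then \eqref{eq:j} gives $|s_\omega|'=|\theta_vs|$.

Let $s$ run over the parallel sections of $\D|_S$, which are the same for both foliations. By Lemma~\ref{lemma:killing}, the fields $s_\omega$ form a seven-dimensional space of Killing fields of constant length for $|\cdot|'$. An orthonormal basis of this space consists of seven anticommuting complex structures on $\R^8$, and these generate $\g{so}(8)$. By Lemma~\ref{lemma:killing}(ii), the same fields are Killing for $|\cdot|$. So the two metrics are proportional. They are equal because both have curvature one.

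We can now apply Proposition~\ref{prop:comparison} to the identity of $L$. It gives a bijective submersion $\OO P^2\to M$ that maps leaves onto leaves, and this is the required diffeomorphism.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main1}]
By Proposition~\ref{prop:positive}, $\F$ is of spherical type and $\rho$ is surjective. If $\Rc=0$, the result follows from Theorem~\ref{th:structure}. Assume that $\Rc\neq0$. Then $q=2$ and $W$ has rank three, by Corollary~\ref{cor:flat}, and $d(\F)\geq4$ by Proposition~\ref{prop:defect}. The type $C_3$ is excluded by hypothesis, the type $A_3$ by Proposition~\ref{prop:A3}, and the type $H_3$ by M\"unzner's theorem. So $W$ is reducible, and Proposition~\ref{prop:cayley} completes the proof.
\end{proof}

\end{document}
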